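\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[top=1.2in,bottom=1.4in,left=1.4in,right=1.4in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title[Density of normal subgroups of $\Out(F_n)$]{Density of normal
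subgroups of $\Out(F_n)$ among the measure-preserving transformations
of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $n\geqslant 3$, and consider the representations of the free group
  $F_n$ in a compact simple adjoint Lie group, up to automorphisms of
  the target. We show that $\Out(F_n)$, and each of its non-trivial
  normal subgroups, is dense in the group of all measure-preserving
  transformations of this space. This is the compact counterpart of
  Gilman's theorem on finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be a free group of rank $n\geqslant 3$, and let $G$ be a
compact, connected, simply connected Lie group with simple Lie algebra,
for instance $\SU_2$. The group $\Aut(F_n)$ acts on $\Hom(F_n,G)=G^n$ and
preserves the Haar probability measure $\mu$.
Gelander~\cite{Gelander08} showed that this action is ergodic, following
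work of Goldman~\cite{Goldman07} on $\SU_2$. Recently Cantat, Dupont and
Martin-Baillon~\cite{CDM} classified its orbit closures and invariant
measures when $n$ is large compared to~$G$.

These results have an older model, in which the target is a non-abelian
finite simple group $Q$. Gilman~\cite{Gilman} and Evans~\cite{Evans}
proved that $\Aut(F_n)$ is transitive on the morphisms $F_n\to Q$ which
are already onto on a proper free factor. Moreover, modulo $\Aut(Q)$, it
induces on them the whole alternating or symmetric group. The surveys of
Lubotzky~\cite{Lubotzky11} and Gelander~\cite{Gelander24} pursue the
comparison between finite and compact targets. Ergodicity is the compact
form of the first half of Gilman's theorem. This note settles the problem
raised by the second half: \emph{which measure-preserving
transformations of $G^n$ are limits of automorphisms of~$F_n$?}

Ergodicity does not decide this. The action of $\SL_n(\Z)$ on the torus
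is ergodic, as are all its diagonal powers, and yet $\SL_n(\Z)$ is a
discrete group of transformations. In our case the almost laws of
Thom~\cite{Thom} give automorphisms close to the identity
(compare~\cite{Verjovsky}), but as far as we know no description of the
closure was available, for any $n$ or~$G$.

For a compact metric space $M$ with a probability measure $\mu$, we write
$\Aut(M,\mu)$ for the group of invertible measure-preserving
transformations modulo null sets. Convergence in measure, also called
the weak topology, makes it a Polish group. Let $Z$ be the centre
of~$G$. The compact group $S=Z^n\rtimes\Aut(G)$ acts on $G^n$ by
\[ (z,\alpha)\cdot(x_1,\ldots,x_n)=(z_1\alpha(x_1),\ldots,z_n\alpha(x_n)). \]
We denote by $\cC$ its centralizer in $\Aut(G^n,\mu)$, and by
\[ Y=G^n/S=\Hom(F_n,G/Z)/\Aut(G/Z) \]
the quotient, whose measure is still written $\mu$. For $G=\SU_2$, this
is the character variety $X(F_n,\SO_3)$.

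Our answer holds for normal subgroups as well.

\begin{theorem}\label{thm:main}
  Let $n\geqslant 3$, and let $\Gamma$ be a normal subgroup of
  $\Aut(F_n)$ containing a non-inner automorphism. Then the closure of
  $\Gamma$ in $\Aut(G^n,\mu)$ contains~$\cC$. In particular, every
  non-trivial normal subgroup of $\Out(F_n)$ embeds as a dense subgroup
  of $\Aut(Y,\mu)$.
\end{theorem}

The group $\Aut(F_n)$ normalizes $S$, and the finite index subgroup
acting trivially on $Z^n=\Hom(F_n,Z)$ lies in $\cC$. So the closure of
$\Gamma$ is exactly $\Gamma\cC$, a finite extension of~$\cC$. Both
hypotheses are needed: inner automorphisms act trivially on $Y$, and for
$n=2$ the distance from $[x_1,x_2]$ to $Z$ is an invariant function. The
theorem covers, among others, the free normal subgroups of~\cite{DGO},
whose non-trivial elements are all fully irreducible.

\begin{corollary}\label{cor:main}
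  Let $n$ and $\Gamma$ be as in Theorem~\ref{thm:main}.
  \begin{enumerate}
  \item For every compact connected semisimple Lie group $H$, the action
    of $\Gamma$ on $H^n$ is weakly mixing, hence ergodic.
  \item The representation of $\Gamma$ on the space $L^2_0(Y)$ of
    functions of mean zero is irreducible. The representation of
    $\Out(F_n)$ on $L^2(X(F_n,\SU_2))$ is the sum of three irreducible
    representations.
  \item The group of measure-preserving transformations of $[0,1]$ has a
    dense, finitely presented subgroup with Kazhdan's property~\textup{(T)}.
  \end{enumerate}
\end{corollary}

Item (2) solves, for these targets, the free group version of Goldman's
decomposition problem~\cite[\S 2.2]{Goldman06}. Item (3) strengthens the
theorem of Ibarluc\'ia~\cite{Ibarlucia} that this Polish group has
property~(T).

The method comes from March\'e and Wolff~\cite{MW}, who showed that
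non-central normal subgroups of mapping class groups have almost all
their orbits dense in $\SU_2$ character varieties. They study a product
$\tau_\gamma^q\tau_\delta^{-q}$ of powers of Dehn twists, and pick $q$ by
simultaneous Diophantine approximation. One twisting angle then
approaches a prescribed value, while the other is $o(1/q)$. This speed
is what absorbs the distortion of a $q$-th power.

We transpose their idea to the twists $x_1\mapsto x_1w(x_2,\ldots,x_n)$,
with the word $w$ in the role of the exponent and its length $\ell$ in
the role of~$q$. Lemma~\ref{lem:key} provides words which approach a
prescribed value at one point and are $o(\ell^{-N})$ away from its orbit,
for any~$N$. Such a word keeps its value on a ball of radius about
$1/\ell$, so what it achieves on that ball outweighs what it disturbs
elsewhere. We deduce that words approximate all equivariant maps.
Commutators of the resulting twists then give three-cycles, as in the
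theory of finite permutation groups.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Notation and background}\label{ss:notation}
Let $d$ be the Riemannian distance on $G$ given by the Killing form; it
is invariant under translations and automorphisms. Products carry the
maximum distance. Put $|g|=d(g,1)$, $\|g\|=d(g,Z)$ and
$[g,h]=ghg^{-1}h^{-1}$. For some constant $C$ we have
\begin{equation}\label{eq:comm}
  |[g,h]|\leqslant 2\min(|g|,|h|)\quad\text{and}\quad
  |[g,h]|\leqslant C\,|g|\,|h|.
\end{equation}
The second inequality follows from Taylor's formula near $(1,1)$, and
from the first one elsewhere. Proper closed normal subgroups of $G$ are
central, and every element of $G$ is a commutator~\cite{Goto}.

A word $w\in F_m$ of length $\ell(w)$ defines an $\ell(w)$-Lipschitz map
$w\colon G^m\to G$. For $K\subset G^m$ we set
$|w|_K=\sup_{y\in K}|w(y)|$. We write $F_m'$ for the commutator subgroup.

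Let $S_m=Z^m\rtimes\Aut(G)$ act on $G^m$ as above, so that $S=S_n$. For
$m\geqslant 2$, the set $\Omega_m$ of tuples generating a dense subgroup
of $G$ is open and has full measure~\cite[Lemma~1.4]{Gelander08}. It is
preserved by $S_m$, since the commutators of a dense subgroup generate a
dense subgroup. The action of $S_m$ on $\Omega_m$ is free: if
$(z,\alpha)$ has a fixed point there, then $\alpha$ is trivial on $G/Z$,
so $\alpha=1$ and $z=1$. Hence $\Omega_m$ is a smooth principal bundle.
Taking sections over disjoint open sets which fill almost all of its
base, we obtain a manifold $\Delta_m\subset\Omega_m$ such that
$S_m\times\Delta_m\to G^m$ is a diffeomorphism onto an open set of full
measure. In these coordinates, $\mu$ is the product of the Haar measure
of $S_m$ and a smooth measure on~$\Delta_m$.

In particular we may identify $G^n$, as a measure space, with
$S\times[0,1]$, where $S$ acts by left translations. By Fubini's theorem
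the elements of $\cC$ are then the maps
\begin{equation}\label{eq:model}
  (s,t)\mapsto (s\,u(t),R(t)),
\end{equation}
where $u\colon[0,1]\to S$ is measurable and $R$ is an invertible
measure-preserving transformation of $[0,1]$. An \emph{invariant set} in
$G^m$ will always be a measurable $S_m$-invariant set, and we neglect
null sets. Two invariant subsets of $G^n$ of equal measure are related by
a measure-preserving bijection commuting with~$S$.

A map $f\colon G^m\to G$ is \emph{equivariant} if it is measurable and
$f((z,\alpha)\cdot y)=\alpha(f(y))$. Such a map may be prescribed freely
on $\Delta_m$, and the words of $F_m'$ are examples. Given an index $i$
and an equivariant map $f\colon G^{n-1}\to G$, the \emph{twist}
$\tau_{i,f}$ is the transformation of $G^n$ which replaces $x_i$ with
\[ x_i\,f(x_1,\ldots,x_{i-1},x_{i+1},\ldots,x_n) \]
and keeps the other coordinates. It belongs to $\cC$, it depends
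continuously on $f$ for convergence in measure, and it comes from
$\Aut(F_n)$ when $f$ is a word. Let $\cT\subset\cC$ be the closed group
generated by all twists.

\subsection{Simultaneous approximation by words}
The next definition is modelled on the appropriately approximable pairs
of angles of~\cite{MW}.

\begin{definition}
  Let $x\in G^m$. A compact set $K\subset G^m$ is \emph{negligible from
  $x$} if, for all $g\in G$ and $N\geqslant 1$, there are words
  $w_k\in F_m'$ such that
  \[ w_k(x)\to g\quad\text{and}\quad \ell(w_k)^N\,|w_k|_K\to 0. \]
\end{definition}

For angles, the corresponding property holds almost everywhere. For words
it holds as soon as the symmetries allow it. The proof uses commutators
both to make small elements smaller and to combine conditions, as
in~\cite{Thom}; for finite simple groups the latter device appears
in~\cite{MaurerRhodes}.

\begin{lemma}\label{lem:key}
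  Let $x\in\Omega_m$. Every compact set disjoint from $S_m\cdot x$ is
  negligible from~$x$.
\end{lemma}

\begin{proof}
  Consider the expressions in one variable $t$ of the form
  \[ P(t)=\prod_{j=1}^{M}\,[u_jtu_j^{-1},v_jtv_j^{-1}],\qquad
     M\geqslant 1,\quad u_j,v_j\in F_m. \]
  Evaluating the $u_j$ and $v_j$ at $x$ gives a continuous map
  $P_x\colon G\to G$. For $w\in F_m$, the word $P(w)$ lies in $F_m'$ and
  takes the value $P_x(w(x))$ at $x$. By~\eqref{eq:comm},
  \begin{equation}\label{eq:P}
    |P(w)|_K\leqslant MC\,|w|_K^2,\qquad
    \ell(P(w))\leqslant 4M\ell(w)+L_P,
  \end{equation}
  where $L_P$ depends only on~$P$.

  If $h\notin Z$, the values $P_x(h)$ are dense in $G$ as $P$ varies.
  Indeed, as $x\in\Omega_m$, their closure is the closed normal subgroup
  generated by the commutators of two conjugates of $h$. If it were
  central, these conjugates would generate a non-trivial abelian normal
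  subgroup of $G/Z$, which is impossible.

  Fix a closed ball $O\subset G\setminus Z$ centred at a commutator
  $[g_1,g_2]$. For each $h\in O$, some $P_x$ sends a neighbourhood of $h$
  into $O$. By compactness, finitely many expressions suffice for this.
  Let $M$ bound their numbers of factors, and set $\eps_0=1/(2MC)$.

  \smallskip
  \emph{Step 1. If some word $w$ satisfies $w(x)\in O$ and
  $|w|_K\leqslant\eps_0$, then $K$ is negligible from~$x$.}
  Put $w_0=w$ and $w_{k+1}=P(w_k)$, where at each stage $P$ is chosen in
  our finite list so that $w_{k+1}(x)\in O$. By~\eqref{eq:P} we have
  $MC\,|w_k|_K\leqslant 2^{-2^k}$, whereas $\ell(w_k)$ grows at most
  exponentially. Along a subsequence, $w_k(x)$ tends to some $h\in O$.
  Given $g$, $N$ and $\eta>0$, choose any expression $P$ with
  $d(P_x(h),g)<\eta$. For $k$ large in the subsequence, the word
  $v=P(w_k)$ satisfies $d(v(x),g)<\eta$ and $\ell(v)^N|v|_K<\eta$.

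  \smallskip
  \emph{Step 2. If $K_1$ and $K_2$ are negligible from $x$, so is their
  union.} For $i=1,2$, take a word $v_i$ with
  $|v_i|_{K_i}\leqslant\eps_0/2$ and with $v_i(x)$ close to $g_i$. By the
  first inequality of~\eqref{eq:comm}, Step~1 applies to $[v_1,v_2]$ and
  $K_1\cup K_2$.

  \smallskip
  \emph{Step 3. Each $y\notin S_m\cdot x$ has a compact neighbourhood
  negligible from~$x$.} We use Goursat's argument. Let
  $H\subset G\times G$ be the closure of the group of pairs
  $(w(x),w(y))$, for $w\in F_m$. Its first projection is onto, so
  $H_1=\{g\,;\,(g,1)\in H\}$ is a closed normal subgroup of $G$. Suppose
  that $H_1\subset Z$. Then $H$ defines a continuous surjective morphism
  from its second projection $H_2$ to $G/Z$, sending each $y_i$ to
  $x_iZ$. By dimension, $H_2=G$ and this morphism is a covering. As $G$
  is simply connected, it lifts to some $\alpha\in\Aut(G)$. Thus
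  $x_i\in Z\alpha(y_i)$ for all $i$, contrary to the choice of $y$. Hence
  $H_1=G$, and there is a word with $w(x)\in O$ and $|w(y)|<\eps_0$.
  Step~1 applies to a neighbourhood of~$y$.

  \smallskip
  The lemma follows from Steps 2 and 3 by compactness.
\end{proof}

\subsection{Preliminary observations}
We gather here four elementary facts. The first one says that $\Out(F_n)$
acts faithfully on~$Y$.

\begin{observation}\label{obs:moves}
  If $\varphi\in\Aut(F_n)$ is not inner, there is a non-empty invariant
  open set $U\subset G^n$ disjoint from $\varphi U$.
\end{observation}

\begin{proof}
  Otherwise $\varphi$ acts trivially on the Hausdorff space $Y$, so
  $\|\rho(\varphi(w))\|=\|\rho(w)\|$ for all $w\in F_n$ and
  $\rho\colon F_n\to G$. Choose a non-trivial morphism
  $\iota\colon\SU_2\to G$. If $h\in\SU_2$ has eigenvalues
  $e^{\pm i\theta}$ with $\theta\geqslant 0$ small, then $\|\iota(h)\|$
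  is a fixed positive multiple of $\theta$. For each $w$ we therefore
  have $\tr\rho(\varphi(w))=\tr\rho(w)$ for all
  $\rho\colon F_n\to\SU_2$ near the trivial representation. By analytic
  continuation this holds for all $\rho\colon F_n\to\SL_2(\C)$. By a
  theorem of Horowitz~\cite{Horowitz}, for $n\geqslant 3$ only inner
  automorphisms preserve all these traces.
\end{proof}

A \emph{three-cycle with base $D$} is an element $c\in\cC$ with $c^3=1$,
together with an invariant set $D$, such that $D$, $cD$, $c^2D$ are
disjoint and $c$ is the identity outside their union. This union is its
\emph{support}, and its \emph{triples} are the $(x,cx,c^2x)$ for
$x\in D$. A partition of the base into invariant sets writes $c$ as a
product of three-cycles with disjoint supports. Any countable product of
three-cycles with disjoint supports converges in $\cC$. Three-cycles
whose bases have equal measure are conjugate in~$\cC$.

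\begin{observation}\label{obs:generate}
  The three-cycles generate a dense subgroup of $\cC$.
\end{observation}

\begin{proof}
  We work in the model~\eqref{eq:model}. For disjoint intervals $I$ and
  $J=I+\delta$ and for $b\in S$, let $e_{I,J,b}$ be the involution which
  exchanges $(s,t)$ and $(sb,t+\delta)$ for $t\in I$, and fixes the other
  points. Halving $I$ and $J$ and using $(12)(34)=(123)(234)$, we see
  that it is a product of two three-cycles.

  The $e_{I,J,1}$ generate all permutations of dyadic intervals, which
  are dense among the transformations $R$, see~\cite{Halmos}. The product
  $e_{I,J,1}\,e_{I,J,b}$ has $R=\mathrm{id}$, with $u=b$ on $I$,
  $u=b^{-1}$ on $J$ and $u=1$ elsewhere. Cut an interval into equal parts
  $I_1,\ldots,I_k$, and multiply these products over the pairs
  $(I_j,I_k)$, $j<k$. As $k\to\infty$ we obtain the function $u$ equal to
  $b$ on the interval and to $1$ outside. Such functions generate all
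  step functions, and these are dense.
\end{proof}

Next comes the classical computation for two permutations whose supports
share a single point.

\begin{observation}\label{obs:commutator}
  Let $a,b\in\cC$ be the identity outside invariant sets $A$ and $B$
  respectively, and let $D=A\cap B$. If $aD$ and $bD$ are disjoint from
  $D$, then $[a,b]$ is a three-cycle with base $D$ and triples
  $(x,ax,bx)$.
\end{observation}

\begin{proof}
  The sets $a^{\pm1}D$ lie in $A\setminus B$, where $b$ is the identity,
  and the sets $b^{\pm1}D$ lie in $B\setminus A$, where $a$ is the
  identity. So for $x\in D$, the map $aba^{-1}b^{-1}$ sends $x$ to $ax$,
  $ax$ to $bx$ and $bx$ to $x$. If $y\in A\setminus(D\cup aD)$, then $b$
  fixes $y$ and $a^{-1}y$, so the commutator fixes $y$. If
  $y\in B\setminus(D\cup bD)$, then $a$ fixes $y$ and $b^{-1}y$, with the
  same conclusion.
\end{proof}

Let $G_0$ be the set of $g\in G$ such that $(g,h)\in\Omega_2$ for almost
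every $h$. It has full measure. Call a triple $(x^0,x^1,x^2)$ of points
of $G^n$ \emph{separated} if all their coordinates lie in $G_0$, and if
deleting their third coordinates yields points of $\Omega_{n-1}$ in three
distinct $S_{n-1}$-orbits.

\begin{observation}\label{obs:transitive}
  Let $(x^0,x^1,x^2)$ be separated. For almost every triple
  $(y^0,y^1,y^2)$, there is a diffeomorphism $T\in\cT$ such that
  $Tx^j=y^j$ for $j=0,1,2$.
\end{observation}

\begin{proof}
  A smooth equivariant map $G^{n-1}\to G$ can take any prescribed values
  at three points of $\Omega_{n-1}$ in distinct orbits. To see this, take
  disjoint tubular neighbourhoods of the orbits, define the map on each
  slice as the exponential of a vector times a bump function, and extend
  it by equivariance and by~$1$.

  A smooth twist therefore replaces each $x^j_3$ with $y^j_3$. We then
  correct the other coordinates one after another in the same way. At
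  each stage, the tuple on which the twist depends contains $y^j_3$ and,
  since $n\geqslant 3$, another entry $x^j_i$ or $y^j_i$ with $i\neq 3$.
  For almost every target, all the pairs $(x^j_i,y^j_3)$ and
  $(y^j_i,y^j_3)$ lie in $\Omega_2$, and $y^0_3,y^1_3,y^2_3$ lie in
  distinct $S_1$-orbits, as these orbits are null. So the three tuples
  lie in distinct orbits of $\Omega_{n-1}$, as required.
\end{proof}

\subsection{The proof}
We will deduce the theorem from two propositions. The first one is a
compact form of Hall's lemma on generating tuples of finite simple
groups~\cite{Hall}; see also~\cite{Lubotzky14}. It is here that the speed
of approximation matters.

\begin{proposition}\label{prop:words}
  Let $m\geqslant 2$. Every equivariant map $f\colon G^m\to G$ is a limit
  in measure of words of $F_m'$.
\end{proposition}

\begin{proof}
  Call an equivariant map \emph{simple} if it is constant on each of
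  finitely many disjoint open sets which fill almost all of $\Delta_m$.
  Simple maps are dense, and each of them is the commutator of two simple
  maps. The commutator factors through a continuous map $(G/Z)^2\to G$.
  It is therefore enough to approximate a simple map $f$ modulo~$Z$. Such
  a map is continuous on an invariant open set $V\subset\Omega_m$ of full
  measure.

  For $w\in F_m'$, let $\nu_w$ be the image of $\mu$ under
  $y\mapsto(y,w(y))$. Let $\cM$ be the closure of these measures in the
  compact space of probability measures on $G^{m+1}$. All elements of
  $\cM$ project to $\mu$, so they give full measure to $V\times G$. For
  $v\in F_{m+1}'$, the continuous map
  \[ \Phi_v(y,t)=(y,t\,v(y,t)) \]
  sends $\nu_w$ to $\nu_{w'}$, where $w'=w\,v(\,\cdot\,,w)\in F_m'$.
  Hence it sends $\cM$ into itself.

  Fix $\eps>0$ and set
  \[ \psi(y,t)=\min\bigl(\eps,\|t^{-1}f(y)\|\bigr),\qquad
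     U=\{(y,t)\in V\times G\,;\ \|t^{-1}f(y)\|>\eps\}. \]
  The set $U$ is open, invariant and contained in $\Omega_{m+1}$. The
  function $\psi$ is bounded, and continuous on $V\times G$. So
  $\nu\mapsto\int\psi\,d\nu$ is continuous on $\cM$, and attains its
  minimum at some $\nu$. We claim that $\nu(U)=0$.

  Suppose not, and let $N=\dim G^{m+1}$. There are $p=(y,t)\in U$ and
  $\kappa>0$ such that
  \[ \nu(B(p,r))\geqslant\kappa r^N\quad\text{for all }0<r\leqslant 1. \]
  Indeed, take a closed cube of positive measure in a chart inside $U$,
  cut it into $2^N$ equal closed cubes, keep a heaviest one and repeat;
  $p$ is the limit point. Choose $\delta\in(0,1)$ such that
  $B(p,\delta)\subset U$ and such that $\psi\leqslant\eps/2$ within
  distance $3\delta$ of $(y,f(y))$.

  The compact set $K=G^{m+1}\setminus U$ misses the orbit of $p$. We
  apply Lemma~\ref{lem:key} with the target $t^{-1}f(y)\neq 1$. It gives
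  a word $v\in F_{m+1}'$, of length $\ell\geqslant 1$, such that
  \[ d(t\,v(p),f(y))\leqslant\delta\quad\text{and}\quad
     |v|_K<\frac{\eps}{2}\,\kappa\Bigl(\frac{\delta}{\ell}\Bigr)^N. \]
  Let us bound $\psi\circ\Phi_v-\psi$ from above. On $K$ it is at most
  $|v|_K$, because $\psi$ is $1$-Lipschitz in its last variable. On $U$
  it is at most $0$, because there $\psi$ takes its maximal value $\eps$.
  Finally, as $v$ is $\ell$-Lipschitz, $\Phi_v$ sends
  $B(p,\delta/\ell)\subset U$ within distance $3\delta$ of $(y,f(y))$, so
  on this ball the difference is at most $-\eps/2$. Altogether,
  \[ \int\psi\,d(\Phi_v)_*\nu-\int\psi\,d\nu\ \leqslant\
     |v|_K-\frac{\eps}{2}\,\kappa\Bigl(\frac{\delta}{\ell}\Bigr)^N<0. \]
  This contradicts minimality and proves the claim.

  Thus the function $\max(0,\|t^{-1}f(y)\|-\eps)$ has integral zero for
  $\nu$. It is bounded, and continuous on $V\times G$, so its integral
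  for some $\nu_w$ is less than $\eps^2$. For this word,
  $\|w(y)^{-1}f(y)\|\leqslant 2\eps$ outside a set of measure less
  than~$\eps$.
\end{proof}

\begin{proposition}\label{prop:twists}
  The twists generate a dense subgroup of $\cC$, that is, $\cT=\cC$.
\end{proposition}

To prove it we need a first supply of three-cycles in $\cT$. Let $q$ be
the order of~$Z$. For $i=1,2$, let $\sigma_i$ be the diffeomorphism which
replaces $x_i$ with $x_ix_3^q$. It is a twist, since $x_3^q$ is
equivariant. Let $\sigma_0$ be the identity. Fix $r>0$ so small that the
invariant open set
\[ D_0=\{x\in G^n\,;\ \|x_1\|<r,\ \|x_2\|<r,\ \|x_3^q\|>2r\} \]
is not empty. On $\sigma_1D_0$ we have $\|x_1\|>r>\|x_2\|$, and on
$\sigma_2D_0$ we have $\|x_2\|>r>\|x_1\|$. So the three sets
$\sigma_jD_0$ are disjoint, and remain so when the third coordinate is
deleted. As the $\sigma_j$ preserve $\mu$, it follows that
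$(x,\sigma_1x,\sigma_2x)$ is separated for almost every $x\in D_0$.

\begin{lemma}\label{lem:cycles}
  For every invariant set $D\subset D_0$, the three-cycle $c_D$ with base
  $D$ and triples $(x,\sigma_1x,\sigma_2x)$ belongs to~$\cT$.
\end{lemma}

\begin{proof}
  Write $x=(x_1,x')$, and let $E_0\subset G^{n-1}$ be defined by
  $\|x_2\|<r$ and $\|x_3^q\|>2r$. The map $\sigma_2$ acts on the variable
  $x'$ alone, and $\sigma_2E_0\cap E_0=\emptyset$. Suppose first that $D$
  is a \emph{box}, meaning that
  \[ D=\{x\,;\ x'\in E,\ \|x_1f(x')^{-1}\|<\eta\}\subset D_0 \]
  for some invariant set $E\subset E_0$, some equivariant map
  $f\colon E\to G$ and some $\eta>0$. Extend $f$ to $\sigma_2E$ by
  $f(\sigma_2x')=f(x')$, and by $1$ elsewhere.

  Let $a$ be equal to $\sigma_1$ on $A=G\times E$ and to the identity
  elsewhere. Let $b_0$ be equal to $\sigma_2$ on $\{\|x_1\|<\eta\}$ and
  to the identity elsewhere. Both are twists, because in each case the
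  condition does not involve the coordinate being changed. The element
  $b=\tau_{1,f}\,b_0\,\tau_{1,f}^{-1}$ of $\cT$ is the identity outside
  $B=\{\|x_1f(x')^{-1}\|<\eta\}$. By our extension of $f$, it agrees with
  $\sigma_2$ on $D=A\cap B$. Observation~\ref{obs:commutator} gives
  $c_D=[a,b]\in\cT$.

  In general, invariant subsets of $D_0$ correspond to measurable subsets
  of the product of a ball of $G/Z$ by $E_0\cap\Delta_{n-1}$, with the
  product measure. In this product, any ball times any measurable set is
  a box. By Vitali's covering theorem, $D$ is therefore a limit in
  measure of finite disjoint unions of boxes. Since
  $c_{D\sqcup D'}=c_Dc_{D'}$ and $c_D$ depends continuously on $D$, the
  lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twists}]
  By Observation~\ref{obs:generate}, it suffices to approximate an
  arbitrary three-cycle $c$. Given $\eps>0$, we construct a three-cycle
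  $c'\in\cT$ with the same support such that $d(cx,c'x)\leqslant\eps$
  almost everywhere.

  Every point of $\Omega_n^3$ has a neighbourhood
  $W=S\cdot(V_0\times V_1\times V_2)$, where the $V_j$ are open balls and
  $S$ acts diagonally, with the following property:
  \begin{equation}\label{eq:W}
    \text{two triples of $W$ with the same $j$-th entry, for some $j$,
    are $\eps$-close.}
  \end{equation}
  Indeed $S$ is compact and acts freely and isometrically on $\Omega_n$,
  so for small balls $sV_j\cap V_j\neq\emptyset$ forces $s$ to be close
  to the identity. Countably many such sets cover $\Omega_n^3$. After
  cutting the base of $c$ into countably many invariant pieces, we may
  assume that all its triples lie in a single $W$. Let $A_0$ be the base
  and $A_j=c^jA_0$, so that $A_j\subset S\cdot V_j$.

  Consider the three-cycles in $\cT$ whose base has positive measure and
  whose triples lie in $W\cap(A_0\times A_1\times A_2)$. Take a maximal
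  family of these with disjoint supports. It is countable, and its
  product $c'$ lies in $\cT$. Let $A_j'$ be the part of $A_j$ outside the
  support of $c'$. These three invariant sets have the same measure. If
  it is zero, we are done by~\eqref{eq:W}.

  Suppose it is positive. As $S\cdot V_j$ is a countable union of
  translates of $V_j$, each $A_j'\cap V_j$ has positive measure. Fix
  $x\in D_0$ such that $(x,\sigma_1x,\sigma_2x)$ is separated. By
  Observation~\ref{obs:transitive}, there is a diffeomorphism $T\in\cT$
  such that $T\sigma_jx$ is a Lebesgue density point of $A_j'\cap V_j$
  for $j=0,1,2$. Then $x$ is a density point of $D_0$ and of the three
  sets $(T\sigma_j)^{-1}(A_j'\cap V_j)$, hence of their intersection. The
  invariant set
  \[ D=\{y\in D_0\,;\ (Ty,T\sigma_1y,T\sigma_2y)\in
     W\cap(A_0'\times A_1'\times A_2')\} \]
  thus has positive measure. By Lemma~\ref{lem:cycles}, $Tc_DT^{-1}$ can
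  be added to our family, which contradicts maximality.
\end{proof}

It remains to pass to a normal subgroup. As in~\cite{MW} we use a
commutator with one of its elements. Here the unwanted factor is removed
by a second commutator, a trick due to Higman~\cite{Higman}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Proposition~\ref{prop:words} with $m=n-1$, the closure of
  $\Aut(F_n)$ contains all twists. By Proposition~\ref{prop:twists} it
  contains $\cC$. Hence $\cC$ normalizes the closure $\overline\Gamma$
  of~$\Gamma$.

  Let $\varphi\in\Gamma$ be non-inner, let $U$ be given by
  Observation~\ref{obs:moves}, and let $a,b\in\cC$ be the identity
  outside $U$. The element
  $[a,\varphi]=a\cdot\varphi a^{-1}\varphi^{-1}$ lies in
  $\overline\Gamma$. Its second factor is the identity outside
  $\varphi U$, so it commutes with $a$ and $b$. Therefore
  \[ [a,b]=[[a,\varphi],b]\in\overline\Gamma. \]
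  For $0<\lambda\leqslant\mu(U)/5$, choose five disjoint invariant
  subsets of $U$ of measure $\lambda$ and identify them with each other.
  Their even permutations form a perfect subgroup of $\cC$, which thus
  lies in $\overline\Gamma$. So $\overline\Gamma$ contains a three-cycle
  with base of measure $\lambda$, and by conjugation it contains all of
  them. Every three-cycle is a finite product of three-cycles with small
  bases. By Observation~\ref{obs:generate}, $\cC\subset\overline\Gamma$.

  Finally, \eqref{eq:model} shows that every element of $\Aut(Y,\mu)$
  lifts to $\cC$. Convergence in measure descends to $Y$, so the image of
  $\Gamma$ in $\Aut(Y,\mu)$ is dense. By Observation~\ref{obs:moves},
  $\Out(F_n)$ injects into $\Aut(Y,\mu)$.
\end{proof}

\section{Proof of Corollary~\ref{cor:main}}

The actions of $\Aut(G^n,\mu)$ on $L^2(G^n)$ and $L^2(G^n\times G^n)$ are
strongly continuous. By Theorem~\ref{thm:main}, every vector or closed
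subspace preserved by $\Gamma$ is then preserved by $\cC$. We use the
model~\eqref{eq:model} throughout.

\smallskip
(1) Let $F(s,t,s',t')$ be a square-integrable function fixed by the
diagonal action of $\cC$. Take $u$ constant on an interval $I$ and trivial
outside. We find that $F$ does not depend on $s$ where $t\in I$ and
$t'\notin I$. Varying $I$, we see that $F$ depends neither on $s$ nor,
likewise, on $s'$. Taking for $R$ a mixing transformation shows that $F$
is constant. So $\Gamma$ is weakly mixing on $G^n$. Weak mixing passes to
finite products and to factors, and $H$ is a quotient of a finite product
of groups such as~$G$.

\smallskip
(2) Let $p_k$ be the orthogonal projection of $L^2_0(Y)=L^2_0([0,1])$ onto
the functions constant on the dyadic intervals of length $2^{-k}$. The
permutations of these intervals act irreducibly on the image of $p_k$. If
a bounded operator $L$ commutes with $\Aut(Y,\mu)$, then $p_kLp_k$ is
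therefore a scalar multiple of $p_k$. The scalar does not depend on $k$
because the images increase, and $p_k$ tends strongly to the identity. So
$L$ is scalar, and $L^2_0(Y)$ is irreducible.

For $G=\SU_2$ we have $S=Z^n\times\SO_3$, so $X(F_n,\SU_2)$ is identified
with $Z^n\times[0,1]$. Its $L^2$ space is the sum of the spaces
$H_\chi=\chi\otimes L^2([0,1])$, where $\chi$ runs over the characters of
$Z^n$. The trivial character gives $\C\oplus L^2_0(Y)$. For $\chi\neq 1$,
the maps $u$ act on $H_\chi$ by all multiplications by functions with
values $\pm1$. An operator commuting with these is a multiplication
operator, and it is scalar if it also commutes with the maps $R$. So
$H_\chi$ is irreducible under $\cC$. The constant maps $u$ show that these
representations are pairwise inequivalent. Since $\Out(F_n)$ permutes the
non-trivial characters transitively, it acts irreducibly on
$\bigoplus_{\chi\neq1}H_\chi$, which is the third summand.

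\smallskip
(3) The group $\Aut(F_5)$ has property~(T), by Kaluba, Nowak and
Ozawa~\cite{KNO}. So does its quotient $\Out(F_5)$, which is finitely
presented and embeds densely in $\Aut(Y,\mu)$ by Theorem~\ref{thm:main}.
As a measure space, $Y$ is isomorphic to $[0,1]$. \qed

\end{document}
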